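\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{Question}{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bx}{\mathbf x}
\newcommand{\RG}{\mathbf{R}\Gamma}
\DeclareMathOperator{\Spec}{Spec}
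\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title[Almost vanishing in all characteristics]{Almost vanishing of local cohomology of absolute integral closures in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
K.~Shimomoto obtained partial results on the almost vanishing of the local cohomology of $R^+$ in mixed characteristic, and B.~Bhatt later proved that $R^+$ is Cohen-Macaulay modulo $p$. We prove that, for an excellent domain $R$ of any characteristic, $H^i_I(R^+)$ is $v$-almost zero for every ideal $I$, every $i<\hgt I$ and every real valuation $v$. In mixed characteristic this removes the need to work modulo a power of $p$. In equal characteristic zero it answers a question of Roberts, Singh and Srinivas. For complete normal local domains, we determine exactly the integral closure of the annihilator of the classes that come from $R$.
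\end{abstract}

\maketitle

\section{Introduction}

This paper is about the annihilators of the local cohomology modules of $R^+$, the integral closure of a Noetherian domain $R$ in an algebraic closure of its fraction field. Let $v$ be a real valuation that is non-negative on $R^+$. An $R^+$-module is \emph{$v$-almost zero} if each of its elements is killed by elements of arbitrarily small value. Our motivation is the following question. Its first part was raised by Shimomoto \cite{Sh} in mixed characteristic, and by Roberts, Singh and Srinivas \cite[Question 1.5]{RSS} in general.

\begin{Question}
Let $(R,\fm)$ be a complete local domain. Is $H^i_\fm(R^+)$ $v$-almost zero for $i<\dim R$? Is $R^+$ moreover almost Cohen-Macaulay, in the sense that
$$((x_1,\dots,x_{j-1})R^+:x_j)/(x_1,\dots,x_{j-1})R^+$$
is $v$-almost zero for every system of parameters $x_1,\dots,x_d$ and every $j$?
\end{Question}

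In characteristic $p>0$ these modules vanish, by Hochster and Huneke \cite{HH2}. In mixed characteristic and dimension three, Heitmann \cite{He1,He2} showed that $g^{1/n}$ kills $H^2_\fm(R^+)$ for all $g\in\fm$ and $n\ge1$. For higher dimension, let $V$ be an unramified complete discrete valuation ring with perfect residue field, and put $R_n=V[p^{1/p^n}][[x_2^{1/p^n},\dots,x_d^{1/p^n}]]$ and $R_\infty=\bigcup R_n$. The main result of \cite{Sh}, Theorem 3.6 there, reads as follows for $S^+$.

\begin{Theorem}[Shimomoto]\label{sh}
Let $S$ be a module-finite extension domain of $R_n$ containing $p^{1/p}$, and let $0<k<d$. If $H^{k-1}_\fm(S)=0$ and $H^k_\fm(S)$ has finite length, then the map $H^k_\fm(S)\otimes_{R_n}R_\infty\to H^k_\fm(S^+)$ shrinks the normalized length of the $p^{1/p}$-torsion submodule by a factor of at least $p^{d-1}$.
\end{Theorem}

He also proves that $H^k_\fm(S^+)$ is $v$-almost zero if it has almost finite length and $H^{k-1}_\fm(S^+)$ has normalized length zero \cite[Theorem 3.4]{Sh}. Both results allow other semi-perfect algebras in place of $S^+$; see \cite{CLMST} for later work on normalized length over perfectoid algebras. For $S^+$, they were superseded by the next theorem \cite[Theorem 1.1]{Bh}, which is due to \cite{HH2} when $p=0$ in $R$.

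\begin{Theorem}[Bhatt]\label{bhatt}
Let $R$ be an excellent domain and $p$ a prime number. For every prime ideal $P\ni p$ of $R$, every system of parameters of $R_P/pR_P$ is a regular sequence on $(R^+/pR^+)_P$.
\end{Theorem}

This settles the first part of the Question when the residue characteristic is positive. It leaves open what happens away from $p$. There exact vanishing is false, because a normal $\QQ$-algebra splits off its finite extensions. In mixed characteristic, the known results trivialize a relation on parameters only modulo $p^N$ \cite{HM,Bh}. In equal characteristic zero, the results we know of concern graded rings: the degree zero part of $H^2_\fm$ \cite[Theorem 3.4]{RSS}, and dimension two \cite{RSS,BS}. Our main theorem has no restriction on the characteristic or on the support.

\begin{Theorem}\label{A}
Let $R$ be an excellent domain, $v$ a real valuation non-negative on $R^+$, and $I=(\bx)$ an ideal of $R$. For $i<\hgt I$, the local cohomology $H^i_I(R^+)$ and the Koszul cohomology $H^i(\bx;R^+)$ are $v$-almost zero. In particular, both parts of the Question have a positive answer.
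\end{Theorem}

One would next like to have Heitmann's form of the statement, in which the roots of a single element do the killing. This is false, but it becomes true after taking an integral closure. Let $\fc_R\subset R^+$ be the ideal of elements that kill the image of $H^i(\bx;R)\to H^i(\bx;R^+)$ for all sequences $\bx$ in $R$ and all $i<\hgt(\bx)$. It also kills the image of $H^i_I(R)$ for all $I$ and $i<\hgt I$. Let $\fn\subset R$ be the intersection of the primes $P$ such that $P\cap\ZZ=0$ and $R_P$ is not Cohen-Macaulay.

\begin{Theorem}\label{B}
Let $R$ be a normal domain that is a quotient of an excellent regular ring of finite dimension, for instance a complete normal local domain. Then the integral closure of $\fc_R$ is
$$\overline{\fc_R}=\sqrt{\fn R^+}.$$
If $\fn\ne R$, then for every non-zero $g\in R$ we have $g^{1/n}\notin\fc_R$ for all large $n$.
\end{Theorem}

There is also a version for one cohomology module at a time, which is the closest in form to Theorem \ref{sh}. It needs neither finite length nor a hypothesis on $H^{k-1}_\fm(S)$.

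\begin{Theorem}\label{C}
Let $(S,\fm)$ be a complete local domain of any characteristic and let $k<\dim S$. If $g\in S$ kills $H^k_\fm(S)$, then every root $g^{1/n}$ is integral over the annihilator in $S^+$ of the image of $H^k_\fm(S)\to H^k_\fm(S^+)$.
\end{Theorem}

We use Theorem \ref{bhatt} and do not reprove it. So Theorems \ref{A} and \ref{C} are new only when the support is not contained in a fibre of positive characteristic.

The paper is arranged as follows. Section 2 provides a substitute for the Frobenius map. Over any Noetherian ring, the higher cohomology of a globally generated line bundle is killed, on finite covers, by sections of arbitrarily small degree (Theorem \ref{small}). For standard graded rings this is what \cite[Question 3.3]{RSS} asks for. It follows that $R\to R^+$ almost factors through the cohomology of any blowup. Section 3 then finds blowups on which the lower local cohomology dies. For Theorem \ref{A} we take a resolution of singularities, whose cohomology is a Cohen-Macaulay complex, as Roberts observed \cite{Ro2}. For Theorems \ref{B} and \ref{C} we construct a blowup that changes nothing outside $g=0$. The plan of comparing $R^+$ with the cohomology of proper covers follows \cite{Bh}; see also \cite{Sc2} for big Cohen-Macaulay algebras and blowups.

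\section{Small sections on finite covers}

In this section $A$ is a Noetherian ring, $Y$ is an integral projective $A$-scheme, and $\overline K$ is an algebraic closure of its function field. Let $Y^+$ be the normalization of $Y$ in $\overline K$. It is the limit of the schemes $\Spec_Y\mathcal A$, where $\mathcal A$ runs over the coherent $\cO_Y$-subalgebras of $\cO_{Y^+}$. We call these schemes \emph{finite models}. The following properties will be used freely.
\begin{enumerate}
\item Line bundles, sections and cohomology classes on $Y^+$ descend to finite models.
\item If $Y'$ is a finite model and $W\to Y'$ is finite and surjective, then $Y^+\to Y'$ lifts to $W$. The lift factors through a finite model that is finite over $W$.
\item The Cartier divisors on $Y^+$ form a $\QQ$-vector space, and every section of $\cO(nD)$ is the $n$-th power of a section of $\cO(D)$.
\end{enumerate}
Property (1) is the usual limit formalism. For (2), choose a $\overline K$-point of the generic fibre of $W$ and extend it by integrality. For (3), extract roots in $\overline K$ and use that $Y^+$ is normal.

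A divisor on $Y^+$ is \emph{ample} if its line bundle comes from an ample one on a finite model. Positive rational combinations of ample divisors are ample. By (3), ample divisors on $Y^+$ are globally generated. We fix an ample divisor $H$.

\begin{Definition}
A class $\eta\in H^j(Y^+,\cO(D))$ is \emph{negligible} if the following holds. For every point $y\in Y^+$ and every rational $\epsilon>0$, there is a section $s$ of $\cO(\epsilon H)$, not vanishing at $y$, such that $s\eta=0$ in $H^j(Y^+,\cO(D+\epsilon H))$.
\end{Definition}

A class in $H^1$ is an extension, and we kill it on a hypersurface in the associated $\PP^1$-bundle. Such bundles are also the tool of \cite{BS} over curves. We first find a suitable hypersurface when the extension is split, and then deform it.

Let $P$ be the scheme of lines in $\cO(1)\oplus\cO$ over $\PP^n_\ZZ$, where $n\geq1$. Let $L$ be the pull-back of $\cO(1)$, and let $M^{-1}\subset L\oplus\cO$ be the tautological line bundle. The inclusion is given by sections $w$ of $L\otimes M$ and $z$ of $M$. The divisor $Z=\{z=0\}$ is a copy of $\PP^n_\ZZ$, and $M|_Z\simeq L^{-1}|_Z$. The next lemma amounts to finding a hypersurface in $\PP^{n+1}$ with large Seshadri constant at a point. Over $\mathbb C$ these are known to exist \cite{It}; we give a direct construction over $\ZZ$.

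\begin{Lemma}\label{hyp}
For every $N\ge1$ there are integers $b>a>0$ and a section $\sigma$ of $M^a\otimes L^b$ such that $M^a\otimes L^b$ is ample on $P$, and $L\otimes M^{-N}$ is ample on the zero scheme of $\sigma$.
\end{Lemma}

\begin{proof}
Put $k=N+2$. Let $X$ be the blowup of $\PP^n_\ZZ$ along $x_1=\dots=x_n=0$, with exceptional divisor $E$ and hyperplane class $h$. Then $kh-lE$ is ample for $0<l<k$. Consider the $n+1$ forms
$$x_1^k,\qquad x_{i+1}^k-x_0^{k-1}x_i\quad(1\le i\le n-1),\qquad x_0^{k-1}x_n.$$
At a common zero we get successively $x_1=0,\dots,x_n=0$. On the chart $x_0=1$, the ideal that they generate contains successively $x_n,\dots,x_1$. So they generate the ideal sheaf of the centre, and hence the line bundle $\cO(kh-E)$ on $X$. As this bundle is ample, they define a finite morphism $X\to\PP^n_\ZZ$, which is surjective for dimension reasons.

The section $x_0^k$ of $\cO(kh)$ and the canonical section of $\cO(E)$ have no common zero. They lift this morphism to a finite morphism $\iota:X\to P$ with
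$$\iota^*L=\cO(kh-E),\qquad \iota^*M=\cO(E),\qquad \iota^{-1}(Z)=E.$$
The image $W$ of $\iota$ is a prime divisor on the regular scheme $P$. Let $\sigma$ be its equation, a section of some $M^a\otimes L^b$. Here $a>0$ is the degree of $W$ over $\PP^n_\ZZ$. We have $W\neq Z$, and $W$ meets $Z$ in the fibre over $\QQ$. So $\cO(W)|_Z=\cO(b-a)$ has positive degree.

The sections $w,x_0z,\dots,x_nz$ of $L\otimes M$ embed $P$ in $\PP^{n+1}\times\PP^n$, and $M^a\otimes L^b$ is the restriction of $\cO(a,b-a)$. Hence it is ample. Finally, $\iota^*(L\otimes M^{-N})=\cO(kh-(N+1)E)$ is ample, and ampleness descends along the finite surjection $X\to W$.
\end{proof}

\begin{Proposition}\label{key}
Let $L$ be an ample line bundle on $Y^+$, and let $\eta\in H^1(Y^+,L)$, $y\in Y^+$ and $N\ge1$. Then there are a line bundle $M$ on $Y^+$ and a section $z$ of $M$ such that $z$ does not vanish at $y$, $z\eta=0$ in $H^1(Y^+,L\otimes M)$, and $L\otimes M^{-N}$ is ample.
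\end{Proposition}

\begin{proof}
After replacing $Y$ by a finite model, we may assume that $\eta$ is defined on $Y$ and that $L$ is the pull-back of $\cO(1)$ under a finite morphism $Y\to\PP^n_A$ with $n\ge1$. On $Y\times_A\Spec A[t]$ form the extension
$$0\to L\to\mathcal E\to\cO\to0$$
with class $t\eta$. Let $\cP$ be the scheme of lines in $\mathcal E$, with tautological bundle $M^{-1}$. The composite $M^{-1}\to\mathcal E\to\cO$ is a section $z$ of $M$, and it vanishes at exactly one point of each fibre $\PP^1$. Since $z:M^{-1}\to\cO$ lifts to $\mathcal E$, the pull-back of the extension along $z$ splits. That is,
\begin{equation}\label{split}
z\cdot t\eta=0\quad\text{in } H^1(\cP,L\otimes M).
\end{equation}

The extension splits at $t=0$. So the fibre $\cP_0$ over $t=0$ is $P\times_{\PP^n_\ZZ}Y$, which is affine over $P$. Take $a,b,\sigma$ from Lemma \ref{hyp} and put $\mathcal B=M^a\otimes L^b$. Then $\mathcal B$ is ample on $\cP_0$, and $L\otimes M^{-N}$ is ample on the zero scheme of $\sigma$ in $\cP_0$.

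For a proper morphism of Noetherian schemes, a line bundle that is ample on a fibre is relatively ample near that fibre \cite[4.7.1]{EGA}. Every open neighbourhood of $\{t=0\}$ in $\Spec A[t]$ contains $\Spec A[t]_h$ for some $h\in1+tA[t]$. So $\mathcal B$ is ample on the part $\cP_h$ of $\cP$ over $A[t]_h$, for such an $h$. Choose $m>0$ so that $H^1(\cP_h,\mathcal B^m)=0$ and $\mathcal B^m$ is generated by sections $e_1,\dots,e_r$. Since $t$ is a non-zerodivisor on $\cO_\cP$, the section $\sigma^m$ extends to a section $s_0$ on $\cP_h$. Put $s_i=s_0+te_i$ for $1\le i\le r$. All the $s_i$ restrict to $\sigma^m$ on $\cP_0$. After replacing $h$ by a multiple in $1+tA[t]$, we may therefore assume that $L\otimes M^{-N}$ is ample on the zero scheme of each of $s_0,\dots,s_r$ in $\cP_h$.

We now specialize $t$ to a unit. Let $l>\deg h$, and let $\tau\in\overline K$ be a root of $t^l+h(t)$. This polynomial is monic with constant term $1$. So $\tau$ is a unit of $\Gamma(Y^+,\cO)$, and so is $h(\tau)=-\tau^l$. Let $Y'$ be a finite model on which $\tau$ is defined. Then $t\mapsto\tau$ gives a finite morphism $Y'\to Y\times_A\Spec A[t]_h$. Let $\cP'\to Y'$ be the pull-back of $\cP_h$. As $\tau$ is a unit, $s_0,\dots,s_r$ generate $\mathcal B^m$ on $\cP'$.

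Let $y'\in Y'$ be the image of $y$. Choose $i$ so that $s_i$ does not vanish at the zero of $z$ in the fibre over $y'$, and let $W\subset\cP'$ be the zero scheme of $s_i$. The bundle $L\otimes M^{-N}$ is ample on $W$ and has negative degree on the fibres of $\cP'\to Y'$. So $W$ contains no fibre. It meets every fibre because $a>0$. Thus $W\to Y'$ is finite and surjective, and there is a lift $Y^+\to W$. The pull-backs of $M$ and $z$ have the required properties, by \eqref{split} and the choice of $i$.
\end{proof}

We can now prove the main result of this section.

\begin{Theorem}\label{small}
Let $D$ be a globally generated Cartier divisor on $Y^+$. Then every class in $H^j(Y^+,\cO(D))$ with $j>0$ is negligible.
\end{Theorem}

\begin{proof}
We use induction on $j$, for all $D$ at once. Let $\eta\in H^j(Y^+,\cO(D))$.

Suppose that $j=1$, and fix $y$ and $\epsilon$. Choose a section $s_1$ of $\cO(\epsilon H)$ not vanishing at $y$. The divisor $D_1=D+\epsilon H$ is ample. Choose $N$ so that $\epsilon H-D_1/N$ is ample. Proposition \ref{key}, applied to $s_1\eta$, gives a divisor $B$ and a section $z$ of $\cO(B)$ such that $z(y)\ne0$, $zs_1\eta=0$, and $D_1-NB$ is ample. Then
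$$\epsilon H-B=(\epsilon H-D_1/N)+(D_1-NB)/N$$
is ample, so it has a section $s_2$ not vanishing at $y$. The section $s_2zs_1$ of $\cO(2\epsilon H)$ kills $\eta$ and does not vanish at $y$.

Now let $j\ge2$. The bundle $\cO(H)$ comes from a morphism of a finite model to some $\PP^n_A$. Multiplication of binary linear forms gives a finite surjection $(\PP^1)^n\to\PP^n$, under which $\cO(1)$ pulls back to $\cO(1,\dots,1)$. By property (2) we may write $H\sim F_1+\dots+F_n$ on $Y^+$, where $\cO(F_i)$ is generated by two sections $a_i,b_i$. Take a finite model on which these data and $\eta$ are defined and $H$ is ample. By Serre vanishing on this model, there is an $m$ such that
\begin{equation}\label{serre}
c_1^m\cdots c_n^m\,\eta=0\quad\text{for all choices of } c_i\in\{a_i,b_i\}.
\end{equation}

We claim the following. Let $D'$ be globally generated and $\theta\in H^j(Y^+,\cO(D'))$. If $a_i^m\theta$ and $b_i^m\theta$ are negligible, then so is $\theta$. Indeed, fix $y$ and $\epsilon$. Choose sections $s_1,s_2$ of $\cO(\epsilon H)$, not vanishing at $y$, which kill $a_i^m\theta$ and $b_i^m\theta$ respectively. Put $D''=D'+2\epsilon H$ and consider the Koszul sequence
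$$0\to\cO(D'')\xrightarrow{(a_i^m,\,b_i^m)}\cO(D''+mF_i)^{\oplus2}\to\cO(D''+2mF_i)\to0.$$
The class $s_1s_2\theta$ is the boundary of some $\xi\in H^{j-1}(Y^+,\cO(D''+2mF_i))$. By induction, $\xi$ is killed by a section $s_3$ of $\cO(\epsilon H)$ not vanishing at $y$. Then $s_1s_2s_3\theta=0$, which proves the claim.

Starting from \eqref{serre}, the claim shows by descending induction on $i$ that all the classes $c_1^m\cdots c_i^m\eta$ are negligible. The case $i=0$ is the theorem.
\end{proof}

We next translate this into commutative algebra. Let $R$ be a Noetherian domain and $\overline K$ the fraction field of $R^+$. The integral closure of an ideal $\fc\subset R^+$ is $\overline\fc=R^+\cap\bigcap_V\fc V$, where $V$ runs over the valuation rings of $\overline K$ containing $R$ \cite[Proposition 6.8.2]{HS}.

\begin{Definition}
Let $\fb$ be an ideal of $R$. An ideal $\fc\subset R^+$ is \emph{$\fb$-dense} if $\sqrt{\fb R^+}\subset\overline\fc$. Equivalently, for every $g\in\fb$, every $n\ge1$ and every $V$ as above, there is a $c\in\fc$ with $g\in c^nV$. An $R^+$-module is \emph{$\fb$-almost zero} if each of its elements has a $\fb$-dense annihilator.
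\end{Definition}

If $g\in c_1^{2n}V$ and $g\in c_2^{2n}V$, then $g\in(c_1c_2)^nV$. Hence the $\fb$-almost zero modules are closed under extensions, as well as under submodules and quotients. If $\fb\ne0$, then a $\fb$-dense ideal contains elements of arbitrarily small value, for every real valuation $v$ non-negative on $R^+$.

\begin{Corollary}\label{factor}
Let $Y$ be the blowup of $\Spec R$ along an ideal $\fb\neq0$, and define $H$ by $\cO(H)=\fb\cO_{Y^+}$.
\begin{enumerate}
\item The $R^+$-module $H^j(Y^+,\cO(lH))$ is $\fb$-almost zero for $j>0$ and $l\ge0$.
\item There is a $\fb$-dense ideal $\fd\subset R^+$ such that, for each $c\in\fd$, the $R$-linear map $R\to R^+$, $1\mapsto c$, factors through $R\to\RG(Y,\cO_Y)$ in the derived category $D(R)$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(1) The divisor $H$ is ample, $-H$ is effective, and $\Gamma(Y^+,\cO)=R^+$. Fix a class $\eta$, an integer $n$ and a valuation ring $V$. By properness, $V$ has a centre $y$ on $Y^+$. Theorem \ref{small} gives $c\in\Gamma(Y^+,\cO(H/n))\subset R^+$ which generates $\cO(H/n)$ at $y$ and kills $\eta$ in $H^j(Y^+,\cO(lH+H/n))$. Then $c^nV=\fb V$. Since $\cO(lH+H/n)\subset\cO(lH)$, we also have $c\eta=0$ in $H^j(Y^+,\cO(lH))$.

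(2) Put $K=\RG(Y,\cO_Y)$ and $K^+=\RG(Y^+,\cO)$, and let $C$ be the cone of $R^+\to K^+$. By (1), $C$ is a bounded complex of $R^+$-modules with $\fb$-almost zero cohomology. Represent $K$ by a bounded above complex of finite free $R$-modules. For an $R^+$-module $N$, each $\Ext^i_R(K,N)$ is then a subquotient of a finite sum of copies of $N$. Induction on the length of $C$ shows that $\Hom_{D(R)}(K,C)$ is $\fb$-almost zero.

Let $\rho:K\to K^+$ be the pull-back map, and let $\fd$ be the annihilator of its image in $\Hom_{D(R)}(K,C)$. For $c\in\fd$, the map $c\rho$ lifts to a map $K\to R^+$. On $H^0$ this lift sends $1$ to $c$.
\end{proof}

\section{Applications to local cohomology modules}

We write $R_\QQ=R\otimes_\ZZ\QQ$. For a sequence $\bx$ and a complex $C$, we write $H^i(\bx;C)$ for Koszul cohomology. Local cohomology is the colimit of Koszul cohomology on powers of $\bx$. Besides Theorem \ref{bhatt}, we use the following results, in which all schemes are Noetherian, excellent and defined over $\QQ$.

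\begin{enumerate}
\item[(R)] \emph{Resolution} \cite{Te1,Te2}. Let $X$ be integral and $Z\subsetneq X$ a closed subscheme. There is a blowup $X'\to X$, with centre supported in the union of $Z$ and the singular locus, such that $X'$ is regular and the preimage of $Z$ is a Cartier divisor with simple normal crossing support.
\item[(V1)] \cite[Theorem 1.1]{CR}. If $f:X'\to X$ is a projective birational morphism of regular schemes, then $\mathbf Rf_*\cO_{X'}=\cO_X$.
\item[(V2)] \emph{Grauert-Riemenschneider vanishing} \cite[Theorem B(i)]{Mu1}. If $X$ is regular, and is projective and birational over a complete local domain, then $H^j(X,\omega_X)=0$ for $j>0$.
\item[(V3)] \emph{Injectivity} \cite[Theorem A(i)]{Mu2}, due to Esnault-Viehweg, Ambro and Fujino for varieties. Let $X$ be regular and projective over a ring with a dualizing complex. Let $\Delta$ be a $\QQ$-divisor with simple normal crossing support and coefficients in $[0,1]$. Let $L$ be a line bundle with $L^m\simeq\cO(m(K_X+\Delta))$ for some $m\geq 1$ such that $m\Delta$ is integral. Then $H^j(X,L)\to H^j(X,L(D))$ is injective for every $j$ and every effective divisor $D$ supported on $\Delta$.
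\end{enumerate}
The proof of Theorem \ref{A} does not use (V1) or (V3).

\begin{Lemma}\label{depth}
Let $C$ be a bounded complex over a Noetherian ring. Suppose that $H^j_P(C_P)=0$ for all $j<h$ and all primes $P\supset(\bx)$. Then $H^j(\bx;C)=0$ for $j<h$.
\end{Lemma}

\begin{proof}
Let $j$ be minimal with $H^j(\bx;C)\ne0$, and let $P$ be an associated prime of this module. Then $P\supset(\bx)$, and $\RG_P(K^\bullet(\bx;C_P))$ has non-zero cohomology in degree $j$. This complex is $K^\bullet(\bx;\RG_P(C_P))$, which has no cohomology in degrees below $h$.
\end{proof}

\begin{Lemma}\label{tf}
Let $R$ be an excellent domain. For $i<\hgt(\bx)$, the abelian group $H^i(\bx;R^+)$ is torsion-free.
\end{Lemma}

\begin{proof}
If $R$ has positive characteristic, the group is zero by Theorem \ref{bhatt} and Lemma \ref{depth}. Otherwise, the same two results give $H^{i-1}(\bx;R^+/pR^+)=0$ for every prime number $p$. So $p$ acts injectively on $H^i(\bx;R^+)$.
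\end{proof}

\begin{Proposition}\label{reduce}
Let $R$ be an excellent domain of characteristic zero, and let $Y'$ be the blowup of $\Spec R_\QQ$ along an ideal $\fb'\ne0$. Suppose that
$$H^i(\bx;R_\QQ)\to H^i(\bx;\RG(Y',\cO))$$
is zero for all $\bx$ and all $i<\hgt(\bx R_\QQ)$. Then $\fc_R$ is $(\fb'\cap R)$-dense.
\end{Proposition}

\begin{proof}
Let $Y$ be the blowup along $\fb=\fb'\cap R$, so that $Y_\QQ=Y'$. Take $\fd$ from Corollary \ref{factor}. Let $c\in\fd$, and let $\theta\in H^i(\bx;R)$ with $i<\hgt(\bx)$. By hypothesis, the image of $\theta$ in $H^i(\bx;\RG(Y,\cO))$ is $\ZZ$-torsion. Hence so is $c\theta\in H^i(\bx;R^+)$. By Lemma \ref{tf} it is zero. Thus $\fd\subset\fc_R$.
\end{proof}

\begin{Theorem}\label{sing}
Let $R$ be an excellent domain. Let $\fs$ be the intersection of the primes $P$ such that $P\cap\ZZ=0$ and $R_P$ is not regular. Then $\fs\neq0$, and $\fc_R$ is $\fs$-dense.
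\end{Theorem}

\begin{proof}
In positive characteristic, $\fs=R$ and $\fc_R=R^+$ by Lemma \ref{tf}. Assume that $R$ has characteristic zero. The regular locus is open, so $\fs\ne0$. By (R) there is an ideal $\fb'\subset R_\QQ$, containing a power of $\fs$, whose blowup $Y'$ is regular.

Let $P$ be a prime of $R_\QQ$. By excellence, $\widehat{R_P}$ is reduced and equidimensional, and the base change of $Y'$ to it is regular. This base change is therefore a disjoint union of resolutions of the components of $\Spec\widehat{R_P}$. By (V2), Grothendieck duality and local duality, $H^j_P(\RG(Y',\cO)_P)=0$ for $j<\hgt P$. Lemma \ref{depth} gives $H^i(\bx;\RG(Y',\cO))=0$ for $i<\hgt(\bx R_\QQ)$, and Proposition \ref{reduce} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
A class in $H^i(\bx;R^+)$ comes from a module-finite extension $S\subset R^+$ of $R$. The ring $S$ is excellent, and $\hgt(\bx S)=\hgt(\bx R)$ by the dimension formula. So the class is killed by $\fc_S$, which contains elements of arbitrarily small value by Theorem \ref{sing}. Passing to the colimit gives the statement for $H^i_I(R^+)$. Finally, the colon module in the Question is a quotient of $H^{j-1}(x_1,\dots,x_j;R^+)$, and $\hgt(x_1,\dots,x_j)=j$.
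\end{proof}

In particular, the dagger closure of Hochster and Huneke \cite{HH1} has the colon-capturing property in every characteristic. This was asked in \cite[\S4]{RSS}.

To pass from the singular locus to the non-Cohen-Macaulay locus, we need a different blowup. The next three lemmas use the following notation. Let $A$ be an excellent regular domain of finite dimension containing $\QQ$. Let $\fq$ be a prime of height $r\ge1$, let $B=A/\fq$, and let $g\in A\setminus\fq$. Write $C^\vee=\mathbf R\!\Hom_A(C,A)$. Apply (R) to the ideal $g\fq$ to obtain $X_1\to\Spec A$, and write
$$\fq\cO_{X_1}=\cO(-Q),\qquad G=\mathrm{div}(g).$$
Let $E$ be the reduced sum of the components of $Q$ that are not components of $G$. It is a $B$-scheme on which $g$ is a non-zerodivisor. Put $W=\RG(E,\cO_E)$. This is a variant of Schwede's description of the Du Bois complex \cite{Sc1}, and Lemma \ref{inj} is modelled on the injectivity theorems of \cite{KS,MSS}.

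\begin{Lemma}\label{cm}
Let $C$ be a bounded complex with finitely generated cohomology supported on $V(\fq)$. If $\Ext^l_A(C,A)=0$ for $l>r$, then $H^i(\bx;C)=0$ for $i<\hgt(\bx B)$.
\end{Lemma}

\begin{proof}
We have $H^i(\bx;C)=\Ext^i_A(K_\bullet(\bx)\otimes C^\vee,A)$. The cohomology of $K_\bullet(\bx)\otimes C^\vee$ lies in degrees $\le r$, and is supported in codimension at least $r+\hgt(\bx B)$. Since $A$ is regular, $\Ext^l_A(N,A)=0$ when $l$ is less than the codimension of the support of a finite module $N$. The lemma follows.
\end{proof}

\begin{Lemma}\label{inj}
For $l\ge2$, the module $\Ext^l_A(W,A)$ embeds in $\Ext^l_A(B,A)[1/g]$.
\end{Lemma}

\begin{proof}
By (V1) there is a triangle $\RG(X_1,\cO(-E))\to A\to W$. Together with Grothendieck duality it gives
$$\Ext^l_A(W,A)=H^{l-1}(X_1,\omega(E)),\qquad\Ext^l_A(B,A)=\Ext^{l-1}_A(\fq,A)$$
for $l\ge2$, where $\omega=\omega_{X_1}$. Let $\alpha:\RG(X_1,\omega(E))\to\fq^\vee$ be the dual of $\fq\to\RG(X_1,\cO(-E))$. It is an isomorphism over $U=\Spec A\setminus V(g\fq)$.

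Let $\theta\in H^{l-1}(X_1,\omega(E))$ be such that $\alpha(\theta)$ is killed by a power of $g$. Then $\theta$ restricts to zero on the preimage of $U$, which is the complement of $E+G$. So $\theta$ dies in $H^{l-1}(X_1,\omega(E+D))$ for some effective divisor $D$ supported on $E+G$. Apply (V3) with $L=\omega(E)$ and $\Delta=E+G/m$ for large $m$. This is allowed because $G$ is principal and has no component in common with $E$. We obtain $\theta=0$.
\end{proof}

\begin{Lemma}\label{tube}
For every $N\ge1$ there is an ideal $\fb\subset B$, containing a power of $g$, whose blowup $Y$ has the following property. Let $\mathcal H^*$ be Koszul cohomology or local cohomology, with any support. If
$$g^N\mathcal H^i(B)=0,\qquad\mathcal H^i(W)=0,\qquad g\mathcal H^{i-1}(W)=\mathcal H^{i-1}(W),$$
then $\mathcal H^i(B)\to\mathcal H^i(\RG(Y,\cO_Y))$ is zero.
\end{Lemma}

\begin{proof}
Choose $e\geq1$ with $Q\le e(E+G)$, and put $k=e(N+1)$. Apply (R) to the ideal $\fq+(g^k)$ to obtain $X_2\to\Spec A$. Let $Y\subset X_2$ be the strict transform of $\Spec B$. It is the blowup of an ideal of $B$ that contains a power of $g$.

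Let $T\subset X_2$ be the open set on which $g^k$ generates the invertible ideal $(\fq,g^k)\cO_{X_2}$. Then $Y\subset T$. Indeed, let $f$ be a local generator at $y\in Y$, and write $g^k=fu$. In the domain $\cO_{Y,y}$, the elements $f$ and $g^k$ generate the same non-zero ideal, so $u$ is a unit at $y$.

By (R), choose a regular blowup $X_3\to X_2$ that dominates $X_1$. Let $T'\subset X_3$ be the preimage of $T$. On $T'$, the pulled-back divisors satisfy $e(E+G)\ge Q\ge kG$, and so $E\ge NG$. Let a subscript $N$ denote the closed subscheme defined by $g^N$. We obtain morphisms of schemes over $B/g^NB$
$$E_N\longleftarrow T'_N\longrightarrow T_N\longleftarrow Y_N.$$
By (V1), the middle one induces an isomorphism on $\RG(-,\cO)$. Therefore $B/g^NB\to\RG(Y_N,\cO)$ factors through $\RG(E_N,\cO)$ in $D(A)$.

The complex $\RG(E_N,\cO)$ is the cone of $g^N$ on $W$. So its $\mathcal H^{i-1}$ vanishes under our hypotheses. Every $\theta\in\mathcal H^i(B)$ is the boundary of some $\xi\in\mathcal H^{i-1}(B/g^NB)$. By the factorization, $\xi$ dies in $\mathcal H^{i-1}(\RG(Y_N,\cO))$. Hence $\theta$ dies in $\mathcal H^i(\RG(Y,\cO))$.
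\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
In positive characteristic both ideals are $R^+$, so we assume that $R$ has characteristic zero.

We first show that $\fc_R$ is $\fn$-dense; normality is not needed for this. It suffices to show that it is $(g)$-dense for each non-zero $g\in\fn$. Write $R_\QQ=B=A/\fq$ as above, adjoining a variable to $A$ if necessary to have $r\ge1$, and lift $g$ to $A$. Since $B[1/g]$ is Cohen-Macaulay, $\Ext^l_A(B,A)[1/g]=0$ for $l\ne r$. By Lemmas \ref{inj} and \ref{cm}, $H^i(\bx;W)=0$ for all $\bx$ and all $i<\hgt(\bx B)$.

Next, a single power $g^N$ kills all $H^i(\bx;B)$ with $i<\hgt(\bx B)$. This is well known (compare \cite{Ro1}), and we recall the reason. Put $C=(\Ext^r_A(B,A)[-r])^\vee$. The natural map $B\to C$ becomes an isomorphism after inverting $g$. So some $g^N$ kills the identity of its cone, and $H^i(\bx;C)=0$ by Lemma \ref{cm}.

The blowup given by Lemma \ref{tube} for this $N$ now satisfies the hypothesis of Proposition \ref{reduce}. Thus $\fc_R$ is $(g)$-dense.

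For the other inclusion, let $K$ be the fraction field of $R$. Let $\mathrm{tr}:\overline K\to K$ be the $K$-linear map that sends an element to the average of its conjugates. As $R$ is normal, $\mathrm{tr}$ splits $R_P\to R^+_P$ whenever $P\cap\ZZ=0$. If such a prime $P$ does not contain $\fc_R\cap R$, then $H^i_P(R_P)\to H^i_P(R^+_P)$ is both zero and injective for $i<\hgt P$. So $R_P$ is Cohen-Macaulay. This shows that $\fc_R\cap R\subset\fn$. The ideal $\fc_R$ is stable under $\mathrm{Gal}(\overline K/K)$. So for $c\in\fc_R$, the non-leading coefficients of the minimal polynomial of $c$ lie in $\fc_R\cap R$. Hence $\fc_R\subset\sqrt{\fn R^+}$, and the latter ideal is integrally closed.

Finally, let $0\ne g\in R$. Let $n$ exceed the order of $g$ at every height one prime of $R_\QQ$. For $u\in R^+_\QQ$, the element $\mathrm{tr}(u/g^{1/n})$ has order greater than $-1$ at all these primes, so it lies in $R_\QQ$. Thus the map $R_\QQ\to R^+_\QQ$, $1\mapsto g^{1/n}$, splits. If $g^{1/n}\in\fc_R$, it follows as before that $R_\QQ$ is Cohen-Macaulay, that is, $\fn=R$.
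\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
If the residue characteristic is positive, then $H^k_\fm(S^+)=0$ by Lemma \ref{tf}. So let $S\supset\QQ$ and $g\ne0$. Write $S=B=A/\fq$, where $A$ is a power series ring over a field, of dimension $e>\dim S$. Then $e-k\geq2$. By local duality, $g$ kills $\Ext^{e-k}_A(S,A)$. Lemma \ref{inj} shows that $\Ext^{e-k}_A(W,A)=0$ and that $\Ext^{e-k+1}_A(W,A)$ has no $g$-torsion. Dually, $H^k_\fm(W)=0$ and $H^{k-1}_\fm(W)$ is $g$-divisible.

By Lemma \ref{tube} with $N=1$, the module $H^k_\fm(S)$ dies on the blowup of an ideal containing a power of $g$. The ideal $\fd$ that Corollary \ref{factor} attaches to this blowup is $(g)$-dense, and it kills the image of $H^k_\fm(S)$ in $H^k_\fm(S^+)$.
\end{proof}

\begin{Remark}
Suppose that $H^k_\fm(S)$ has finite length, as in Theorem \ref{sh}, and let $d=\dim S$. Apply Theorem \ref{C} to powers of generators of $\fm$. For every $n$ we obtain a module-finite extension $S'\subset S^+$ and an ideal $J\subset S'$ that kills the image in $H^k_\fm(S^+)$, with $\fm S'\subset\overline{J^n}$. The multiplicities then satisfy $e(J)\le n^{-d}e(\fm S')$. This is a characteristic-free counterpart of the vanishing of normalized length sought in \cite[Question 1]{Sh}.
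\end{Remark}

Theorem \ref{small} also gives a Brian\c con-Skoda theorem for dagger closure, with no excellence hypothesis. The use of the Koszul complex on the blowup is standard; compare \cite{MMRS}.

\begin{Corollary}
Let $I=(x_1,\dots,x_k)$ be a non-zero ideal in a Noetherian domain $R$, and let $u\in\overline{I^k}$. Then $(IR^+:_{R^+}u)$ is $I$-dense.
\end{Corollary}

\begin{proof}
Let $Y$ be the blowup of $I$, and let $\cO(H)=I\cO_{Y^+}$. Then $u$ is a section of $\cO(kH)$. The $x_i$ generate $\cO(H)$, so the Koszul complex
$$0\to\cO\to\cO(H)^{\oplus k}\to\dots\to\cO((k-1)H)^{\oplus k}\to\cO(kH)\to0$$
is exact. By Corollary \ref{factor}, all its terms have $I$-almost zero higher cohomology. So the last map has $I$-almost zero cokernel on global sections. Its image is contained in $IR^+$.
\end{proof}

We close with a class in mixed characteristic that cannot be seen modulo powers of $p$.

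\begin{Example}
Let $p$ be odd, let $F$ be the Fermat quartic surface over $\ZZ_p$, and put $X=F\times\PP^1$. The ring $R=\bigoplus_{j\geq0}H^0(X,\cO(j,j))$ is a normal domain of dimension five. Its irrelevant ideal $I$ has height four, and $\fn=I$. By the K\"unneth formula,
$$H^3_I(R)=H^2(X,\cO_X)=\ZZ_p\,\eta.$$
By Theorem \ref{bhatt}, $\eta$ becomes divisible by every power of $p$ in $H^3_I(R^+)$. However, the splitting in the proof of Theorem \ref{B} shows that $g^{1/n}\eta\ne0$ there, for every non-zero $g\in R$ and all large $n$. Theorem \ref{B} says that, for $g\in I$, every $g^{1/n}$ is nevertheless integral over the annihilator of $\eta$.
\end{Example}

\end{document}
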